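\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Q}[1]{\sqrt{-1}\partial #1\wedge\bar\partial #1}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title[Continuity of the K\"ahler-Ricci Flow]{Continuity of the K\"ahler-Ricci Flow at Finite Time Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Song and Tian's conjecture on the Gromov-Hausdorff limit of the K\"ahler-Ricci flow at its first singular time. On a projective manifold of any dimension, the flow converges to a compact metric space homeomorphic to the target of the associated contraction, whether or not the volume collapses. For a birational contraction, the limit is the metric completion of its smooth part. The flow passes continuously through the surgery whenever the new variety is smooth. Along the way we show that every K\"ahler-Ricci flow on a compact K\"ahler manifold has bounded diameter up to a finite singular time.
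\end{abstract}

\maketitle

\section{Introduction}

A K\"ahler-Ricci flow on a compact connected K\"ahler manifold $X$ of complex dimension $n$ is a family of K\"ahler forms satisfying
$$\partial_t\omega_t=-\Ric(\omega_t).$$
Let $c_1(X)$ denote the class of the Ricci form. By \cite{TZ}, the flow exists exactly as long as $[\omega_0]-tc_1(X)$ is a K\"ahler class. If it exists for all time and $K_X$ is semi-ample, the Gromov-Hausdorff limit of the normalized flow was determined in \cite{LTZ}. We study the case where the maximal time $T$ is finite. We write $g_t=2\omega_t(\cdot,J\cdot)$, so that $\partial_tg_t=-2\Ric(g_t)$, and we denote the distance function of $g_t$ by $d_t$.

We say that the flow \emph{defines a contraction} $\pi:X\to Y$ if $Y$ is a normal compact K\"ahler space with a smooth K\"ahler form $\omega_Y$, the map $\pi$ is a holomorphic surjection with connected fibers, and
\begin{equation}\label{class}
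[\omega_0]-Tc_1(X)=[\pi^*\omega_Y].
\end{equation}
Such a contraction is expected to exist always. It exists when $X$ is projective: for a rational class $[\omega_0]$ this follows from the rationality and base point free theorems (cf. \cite{KM}), and for a general class it is proved in \cite{DH}. If $\dim Y=n$, then $\pi$ is bimeromorphic and the volume stays positive. If $\dim Y<n$, the general fiber of $\pi$ is Fano and the volume tends to zero.

The analytic minimal model program of Song and Tian (\cite{Ti}, \cite[Section 6]{ST}, see also \cite{So}) predicts that the flow carries out $\pi$ as a surgery of metric spaces. At the time $T$, their conjecture can be stated as follows.
\begin{itemize}
\item[i)] As $t\to T$, the spaces $(X,d_t)$ converge in the Gromov-Hausdorff topology to a compact metric space homeomorphic to $Y$.
\item[ii)] If $\pi$ is bimeromorphic, this space is the completion of the smooth limiting metric on a Zariski open subset of $Y$.
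\item[iii)] In that case the continued flow, which lives on $Y$ for a divisorial contraction and on the flip for a small one, converges to the same space as $t$ decreases to $T$.
\end{itemize}

When $Y$ is a point, i) follows from Perelman's diameter estimate (cf. \cite{SeT}). Song and Weinkove \cite{SW1,SW2} proved the conjecture for blow-downs of divisors to smooth points and to certain orbifold points. Flips with Calabi symmetry and further examples were treated in \cite{SY,So}. In the collapsing case there are results for projective bundles \cite{SSW} and for Fano bundles \cite{JST}. For an arbitrary non-collapsing singularity, Guo, Phong, Song and Sturm \cite{GPSS1} bounded the diameter and obtained limits along subsequences. We know of no earlier proof of i) or ii) without restrictions on the fibers of $\pi$.

Our first theorem is i).

\begin{theorem}\label{t1}
Assume that the flow defines a contraction $\pi:X\to Y$. Then there is a length metric $d$ on $Y$, inducing the analytic topology, such that
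$$\lim_{t\to T}\ \sup_{x,x'\in X}\big|d_t(x,x')-d(\pi(x),\pi(x'))\big|=0.$$
In particular, $(X,d_t)\stackrel{d_{GH}}\longrightarrow(Y,d)$ as $t\to T$.
\end{theorem}

The forms $\omega_t$ converge weakly to a closed positive current $\omega_T$. Let $\mathcal F$ be the set of continuous real functions $f$ on $Y$ whose pull-back to $X$, still denoted by $f$, lies in $W^{1,2}(X)$ and satisfies
\begin{equation}\label{adm}
\Q{f}\le\omega_T
\end{equation}
in the sense of currents. Our second theorem recovers $d$ from $\omega_T$, and it contains ii).

\begin{theorem}\label{t2}
In Theorem \ref{t1}, we have
$$d(y,y')=\sup_{f\in\mathcal F}|f(y)-f(y')|.$$
If $\pi$ is biholomorphic over the complement of a proper analytic subset $S\subset Y$, then $\omega_T$ defines a smooth K\"ahler metric $g_T$ on $Y\backslash S$, and $(Y,d)$ is the metric completion of $(Y\backslash S,g_T)$.
\end{theorem}

The third theorem gives iii) when the surgery produces a manifold.

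\begin{theorem}\label{t3}
In Theorem \ref{t1}, assume that $\pi$ is bimeromorphic. Let $\pi^+:X^+\to Y$ be a bimeromorphic morphism from a compact K\"ahler manifold such that $K_{X^+}$ is $\pi^+$-ample. Let $g_t^+$, $t>T$, be the K\"ahler-Ricci flow on $X^+$ which starts from $\omega_T$. Then
$$(X,g_t)\stackrel{d_{GH}}\longrightarrow(Y,d)\stackrel{d_{GH}}\longleftarrow(X^+,g^+_{t'}),\qquad t\uparrow T,\quad t'\downarrow T.$$
\end{theorem}

For example, let $X$ be the blow-up of a compact K\"ahler manifold $Y$ along a connected submanifold $Z$ of codimension at least two, with exceptional divisor $E$. Take any K\"ahler form $\omega_0$ in $\pi^*\alpha-\varepsilon[E]$, where $\alpha$ is a K\"ahler class and $\varepsilon$ is small. Then the three theorems apply with $X^+=Y$. The case $\dim Z=0$ is that of \cite{SW1,SW2}. Theorem \ref{t3} also covers flips between projective manifolds, with no symmetry assumption, and Theorem \ref{t1} allows Fano fibrations with arbitrary singular fibers.

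\begin{remark}
Theorems \ref{t1} and \ref{t2} put no condition on the singularities of $Y$. However, our estimates concern flows on manifolds. We do not prove iii) for a singular $X^+$, and we do not treat later singular times of a flow on a singular variety.
\end{remark}

Our approach comes from the work of Rong and Zhang \cite{RZ} on extremal transitions and flops of Calabi-Yau manifolds. Their basic estimate, which builds on \cite{DPS} and \cite{To1}, has two steps. First, integration by parts bounds the integral of the trace of the unknown metric, and this bounds distances between most pairs of points. Second, Ricci curvature comparison extends the bound to all points.

No lower Ricci bound is available near a singularity of the flow. We observe that the first step can be carried out against the conjugate heat kernel based at any point, and that the resulting trace estimate is scale invariant. Summing it over all scales replaces the second step. One consequence is the following diameter bound, which was conjectured in general (cf. \cite[Section 6]{To2}) and needs no contraction.

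\begin{theorem}\label{t4}
For any K\"ahler-Ricci flow on a compact K\"ahler manifold with $T<\infty$, there is a constant $D$ such that
$$\diam(X,g_t)\le D,\qquad 0\le t<T.$$
Moreover, the family $\{(X,d_t)\}$ is pre-compact in the Gromov-Hausdorff topology.
\end{theorem}

Section 2 contains the trace estimate and the proof of Theorem \ref{t4}. In Section 3 we show that solutions of the heat equation converge to continuous functions on $Y$, and we deduce Theorem \ref{t1}. In Section 4 we prove that functions in $\mathcal F$ are $1$-Lipschitz. Theorems \ref{t2} and \ref{t3} are proved in Section 5. Appendix A collects the standard facts on heat kernels that we use.

\section{A Priori Estimate}

With our normalization of $g_t$, the Laplacian, the norm of a gradient and the scalar curvature are
$$\Delta h=\tr_\omega\ddb h,\qquad|\nabla h|^2=\tr_\omega(\Q{h}),\qquad R=\tr_\omega\Ric(\omega).$$
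By the maximum principle, $R\ge-R_0$ on $X\times[0,T)$ for a constant $R_0\ge0$. Put
$$N=n+R_0T,\qquad\Box=\partial_t-\Delta.$$
For $s<t$, let $K(x,t;z,s)$ be the heat kernel, and let $d\nu_{x,t;s}=K(x,t;\cdot,s)\,dv_{g_s}$. This is a probability measure on $X$.

\begin{theorem}\label{apriori}
Let $0\le s<t<T$, and let $f$ be $1$-Lipschitz with respect to $d_t$. Then for every $x\in X$,
$$\Big|f(x)-\int_Xf\,d\nu_{x,t;s}\Big|\le2N\sqrt{t-s}.$$
\end{theorem}

Note that the Lipschitz condition refers to the later time $t$. The K\"ahler condition enters through the next lemma.

\begin{lemma}\label{trace}
For $0\le\sigma\le t<T$, let $\psi^t_\sigma=\int_\sigma^t\log(\omega_r^n/\omega_\sigma^n)\,dr$. Then
\begin{equation}\label{e21}
\omega_t=\omega_\sigma-(t-\sigma)\Ric(\omega_\sigma)+\ddb\psi_\sigma^t,\qquad\psi^t_\sigma\le\tfrac12R_0(t-\sigma)^2,
\end{equation}
and for $s<t$ and $x\in X$,
\begin{equation}\label{e22}
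0\le\int_s^t\!\!\int_X\tr_{\omega_\sigma}\omega_t\,d\nu_{x,t;\sigma}\,d\sigma=n(t-s)+\int_X\psi^t_s\,d\nu_{x,t;s}\le N(t-s).
\end{equation}
\end{lemma}

\begin{proof}
The flow equation gives
$$\ddb\psi_\sigma^t=\int_\sigma^t\big(\Ric(\omega_\sigma)-\Ric(\omega_r)\big)dr=(t-\sigma)\Ric(\omega_\sigma)+\omega_t-\omega_\sigma.$$
Since $\partial_r\log\omega_r^n=-R\le R_0$, we obtain (\ref{e21}), and also $\partial_\sigma\psi_\sigma^t=(t-\sigma)R$. The trace of (\ref{e21}) is therefore
\begin{equation}\label{e23}
\tr_{\omega_\sigma}\omega_t=n-(\partial_\sigma-\Delta_{g_\sigma})\psi^t_\sigma.
\end{equation}
Integrate this against $d\nu_{x,t;\sigma}\,d\sigma$, and use (\ref{a1}) and $\psi_t^t=0$.
\end{proof}

The summation over scales is stated separately, because we shall also use it with $t=T$.

\begin{lemma}\label{sum}
Let $s<t\le T$. Let $d\nu_\sigma=K\,dv_{g_\sigma}$, $\sigma\in[s,t)$, be probability measures given by a positive solution $K$ of the conjugate heat equation, and let $f\in W^{1,2}(X)$. Assume that for all $\sigma\in[s,t)$,
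$$\int_X|\nabla\log K|^2d\nu_\sigma\le\frac N{t-\sigma},\qquad\int_\sigma^t\!\!\int_X|\nabla f|_{g_r}^2\,d\nu_r\,dr\le N(t-\sigma).$$
Then the total variation of $\sigma\mapsto\int f\,d\nu_\sigma$ on $[s,t)$ is at most $2N\sqrt{t-s}$.
\end{lemma}

\begin{proof}
Put $\tau=t-\sigma$ and $e(\tau)=\int|\nabla f|^2d\nu_\sigma$. By (\ref{a1}),
$$\Big|\frac d{d\sigma}\int_Xf\,d\nu_\sigma\Big|=\Big|\int_X\langle\nabla f,\nabla\log K\rangle\,d\nu_\sigma\Big|\le\sqrt{\frac{Ne(\tau)}\tau}\le\frac{e(\tau)+N}{2\sqrt\tau}.$$
Since $\int_0^\tau e\le N\tau$, integration by parts gives $\int_0^ae(\tau)\tau^{-1/2}d\tau\le2N\sqrt a$. Take $a=t-s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
Almost everywhere $\Q{f}\le\omega_t$, and so $|\nabla f|^2_{g_\sigma}\le\tr_{\omega_\sigma}\omega_t$. By (\ref{e22}) and Proposition \ref{heat} ii), Lemma \ref{sum} applies to $\nu_{x,t;\sigma}$. These measures tend to $\delta_x$ as $\sigma\to t$.
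\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
We may assume that $t\ge T/2$. Let $f=d_t(x_0,\cdot)$, and let $\bar f$ be its mean value with respect to $g_0$. As in \cite{DPS,RZ},
\begin{equation}\label{e24}
\int_X|\nabla f|^2_{g_0}\,\omega_0^n\le n\int_X\omega_t\wedge\omega_0^{n-1}\le C,
\end{equation}
because the middle term is cohomological. The Poincar\'e inequality of $g_0$ gives $\int|f-\bar f|\,dv_{g_0}\le C$. By Proposition \ref{heat} i), $K(x,t;\cdot,0)\le C$. Hence Theorem \ref{apriori} yields
$$|f(x)-\bar f|\le2N\sqrt T+\int_X|f-\bar f|\,d\nu_{x,t;0}\le C$$
for every $x$. This bounds the diameter by a constant $D$.

Applying Theorem \ref{apriori} to $d_t(x,\cdot)$ at both $x$ and $x'$, we now get
\begin{equation}\label{e25}
d_t(x,x')\le4N\sqrt{t-s}+D\,\|K(x,t;\cdot,s)-K(x',t;\cdot,s)\|_{L^1(g_s)}.
\end{equation}
Given $\varepsilon>0$, fix $s$ with $4N\sqrt{T-s}<\varepsilon/2$. For $t\ge(s+T)/2$, the kernels in (\ref{e25}) lie in a compact subset of $L^1(g_s)$, by Proposition \ref{heat} i). Thus $(X,d_t)$ has an $\varepsilon$-net whose cardinality is bounded independently of $t$. Gromov's criterion gives the pre-compactness.
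\end{proof}

\section{Proof of Theorem \ref{t1}}

From now on the flow defines a contraction $\pi:X\to Y$. We identify $C(Y)$ with the space of continuous functions on $X$ which are constant on the fibers. By (\ref{class}), there is a smooth volume form $\Omega$ with $\ddb\log\Omega=(\pi^*\omega_Y-\omega_0)/T$. Put $\theta_t=((T-t)\omega_0+t\pi^*\omega_Y)/T$. Then $\omega_t=\theta_t+\ddb\varphi_t$, where
\begin{equation}\label{ma}
\dot\varphi_t=\log\frac{(\theta_t+\ddb\varphi_t)^n}{\Omega}.
\end{equation}

We need the following approximation theorem: \emph{every bounded $\omega_Y$-pluri-subharmonic function on $Y$ is a decreasing limit of continuous $\omega_Y$-pluri-subharmonic functions.} It is proved in \cite{CGZ} for a Hodge class on a projective variety, and in \cite{CC} for any normal compact K\"ahler space. Below we abbreviate pluri-subharmonic to psh.

\begin{lemma}\label{pot}
Any smooth solution of (\ref{ma}) on $X\times[s_0,T)$, with $\theta_t+\ddb\varphi_t>0$, converges uniformly as $t\to T$ to a function $\varphi_T\in C(Y)$.
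\end{lemma}

\begin{proof}
In this proof $\omega_t$ and $R_0$ refer to the given solution. We have $\ddot\varphi=-R\le R_0$, so $\dot\varphi\le C$. Thus $\varphi_t-Ct$ decreases, and the pointwise limit $\varphi_T$ is either $\theta_T$-psh or identically $-\infty$. Fix $s$, and put $\tau=T-s$ and $v_s=\varphi_s+\tau\dot\varphi_s$. By Taylor's formula,
\begin{equation}\label{e31}
\varphi_T\le v_s+\tfrac12R_0\tau^2.
\end{equation}
We claim that for any continuous $\theta_T$-psh function $\zeta$,
\begin{equation}\label{e32}
\zeta\le v_s\quad\Longrightarrow\quad\zeta-n\tau\le\varphi_T.
\end{equation}

Let $a=a(t)=(T-t)/\tau$, so that $\theta_t=a\theta_s+(1-a)\theta_T$. Set
$$\Phi_t=a\varphi_s+(1-a)\zeta+n\int_s^t\log a(r)\,dr.$$
Suppose that for some $\varepsilon>0$ and $t_1<T$, the function $\varphi_t-\Phi_t+\varepsilon(t-s)$ attains its minimum over $X\times[s,t_1]$ at a point with $t>s$. At that point the smooth function $\varphi_t-a\varphi_s$ touches $(1-a)\zeta$ from above, up to a constant. Hence $\omega_t\ge a\omega_s$ there, and
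$$\dot\varphi_t\ge\dot\varphi_s+n\log a\ge\frac{\zeta-\varphi_s}\tau+n\log a=\dot\Phi_t.$$
This is impossible at such a minimum. So $\varphi_t\ge\Phi_t$, and letting $t\to T$ proves (\ref{e32}).

Taking $\zeta$ constant shows that $\varphi_T$ is bounded. It is constant on the fibers of $\pi$, which are compact and connected. The induced function is $\omega_Y$-psh on the Zariski open subset of $Y_{\rm reg}$ over which $\pi$ is a submersion. By normality it extends to an $\omega_Y$-psh function on $Y$. The pull-back of this extension equals $\varphi_T$ almost everywhere, and hence everywhere.

We can therefore choose $\theta_T$-psh functions $\zeta_j\in C(Y)$ decreasing to $\varphi_T$. By (\ref{e31}) and compactness, $\zeta_j\le v_s+\frac12R_0\tau^2+\tau$ for large $j$. Then (\ref{e32}) gives
$$0\le\zeta_j-\varphi_T\le\tfrac12R_0\tau^2+(n+1)\tau.$$
As $\tau$ is arbitrary, $\zeta_j\to\varphi_T$ uniformly, and $\varphi_T\in C(Y)$. Dini's theorem shows that $\varphi_t\to\varphi_T$ uniformly.
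\end{proof}

The heat equation is the linearization of (\ref{ma}). The next proof shows that the linearization is uniform up to the time $T$. The combination $w-|\nabla u|^2$ used there is the geodesic curvature of a family of flows, whose evolution was studied by Berman \cite{Be}.

\begin{lemma}\label{lin}
Any smooth solution of $\Box u=0$ on $X\times[s,T)$ converges uniformly as $t\to T$ to a function $u_T\in C(Y)$.
\end{lemma}

\begin{proof}
Let $h=u(\cdot,s)$, and consider $\varepsilon$ so small that $\omega_s+\varepsilon\ddb h\ge\omega_s/2$. Let $\varphi^\varepsilon$ solve (\ref{ma}) with $\varphi_s^\varepsilon=\varphi_s+\varepsilon h$. It exists on $[s,T)$ by \cite{TZ}, and it depends smoothly on $\varepsilon$. Put $u^\varepsilon=\partial_\varepsilon\varphi^\varepsilon$ and $w^\varepsilon=\partial^2_\varepsilon\varphi^\varepsilon$. With respect to the metrics of $\varphi^\varepsilon$,
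$$\Box u^\varepsilon=0,\qquad\Box w^\varepsilon=-|u^\varepsilon_{j\bar k}|^2,\qquad\Box\big(w^\varepsilon-|\nabla u^\varepsilon|^2\big)=|u^\varepsilon_{jk}|^2,$$
where the last identity uses (\ref{a2}). At the time $s$ we have $u^\varepsilon=h$ and $w^\varepsilon=0$. The maximum principle gives $-2\sup|\nabla h|^2_{g_s}\le w^\varepsilon\le0$. Since $u^0=u$,
$$\Big|u-\frac{\varphi^\varepsilon-\varphi}\varepsilon\Big|\le|\varepsilon|\sup|\nabla h|^2_{g_s}\qquad\text{on }X\times[s,T).$$
Apply Lemma \ref{pot} to $\varphi^\varepsilon$ and $\varphi$, and let $\varepsilon\to0$.
\end{proof}

By Lemma \ref{lin}, for $y\in Y$ the measures $\nu_{x,t;s}$ have a weak limit $\nu_{y;s}$ as $t\to T$ and $\pi(x)\to y$. Proposition \ref{heat} i) improves this to
\begin{equation}\label{e33}
K(x,t;\cdot,\cdot)\longrightarrow K_y\quad\text{in }C^\infty_{\rm loc}(X\times[0,T)),\qquad t\to T,\ \pi(x)\to y.
\end{equation}
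Here $K_y$ is a positive solution of the conjugate heat equation, it depends continuously on $y$, and $d\nu_{y;s}=K_y(\cdot,s)\,dv_{g_s}$.

We also recall the parabolic Schwarz estimate (cf. \cite{Zh})
\begin{equation}\label{schwarz}
\omega_t\ge c\,\pi^*\omega_Y,\qquad c>0.
\end{equation}
Indeed, let $e=\tr_{\omega_t}\pi^*\omega_Y$. The Chern-Lu inequality, applied in finitely many local embeddings of $Y$, gives $\Box\log e\le Ae$ where $e>0$. The function $v_t=\varphi_t+(T-t)\dot\varphi_t$ satisfies $\Box v=e-n$, and it is bounded by (\ref{e31}) and $\dot\varphi\le C$. The maximum principle for $\log e-(A+1)v$ then bounds $e$.

\begin{proof}[Proof of Theorem \ref{t1}]
Choose an injective map $\iota:Y\to\mathbb R^k$ which is smooth in local embeddings of $Y$, and put $\varrho(x,x')=|\iota\pi(x)-\iota\pi(x')|$. By (\ref{schwarz}), the gradient and the Laplacian of $\iota\circ\pi$ are bounded uniformly in $t$. Together with (\ref{a1}), this gives
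\begin{equation}\label{e34}
\varrho\le Cd_t,\qquad\int_X\varrho(x,\cdot)^2\,d\nu_{x,t;s}\le C(t-s).
\end{equation}

Suppose that $t_j\to T$, and that $\pi(x_j)$ and $\pi(x'_j)$ tend to the same point. By (\ref{e25}) and (\ref{e33}), $\limsup d_{t_j}(x_j,x_j')\le4N\sqrt{T-s}$ for every $s<T$. Since $Y$ is compact, it follows that for every $\varepsilon>0$ there is a $\delta>0$ such that
\begin{equation}\label{e35}
T-t<\delta,\quad\varrho(x,x')<\delta\quad\Longrightarrow\quad d_t(x,x')<\varepsilon.
\end{equation}
From (\ref{e34}), (\ref{e35}) and the diameter bound, we obtain
$$\epsilon(s):=\sup_{x\in X,\ s<t<T}\int_Xd_s(x,\cdot)\,d\nu_{x,t;s}\longrightarrow0,\qquad s\to T.$$

Fix $x$, and let $u^s$ solve the heat equation with initial value $d_s(x,\cdot)$ at the time $s$. By (\ref{a2}) and the triangle inequality,
\begin{equation}\label{e36}
|\nabla u^s|\le1,\qquad|u^s(x',t)-d_s(x,x')|\le\epsilon(s)\quad\text{for all }x'\in X,\ t>s.
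\end{equation}
Hence $d_t(x,x')\ge u^s(x',t)-u^s(x,t)\ge d_s(x,x')-2\epsilon(s)$ for $t>s$. So $d_t$ converges pointwise as $t\to T$.

By (\ref{e35}) the convergence is uniform, and the limit descends to a continuous pseudo-metric $d$ on $Y$. By (\ref{e34}) it separates points. Thus $d$ is a metric which induces the topology of the compact space $Y$. It is a length metric, being a Gromov-Hausdorff limit of length metrics.
\end{proof}

\section{A Sobolev-to-Lipschitz Theorem}

It remains conceivable that short curves for $g_t$ run through the region where the flow degenerates, so that $\omega_T$ does not see them. The following theorem excludes this.

\begin{theorem}\label{stl}
Every $f\in\mathcal F$ is $1$-Lipschitz on $(Y,d)$.
\end{theorem}

A trace estimate cannot give the constant $1$ directly, since it adds up all $n$ complex directions. We shall rescale at a typical point of a geodesic. There the flow almost splits off a complex line, and we repeat the integration by parts along that line alone.

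By (\ref{e33}), Lemma \ref{lin} and Theorem \ref{t1}, parts ii)--vi) of Proposition \ref{heat} hold for the measures $\nu_{y;\sigma}$, with $T$ and $d$ in place of $t$ and $d_t$. In this section $\tau=T-\sigma$.

\begin{lemma}\label{limit}
Let $y\in Y$ and $0\le\sigma<T$.
\begin{itemize}
\item[i)] There is a continuous function $\psi_\sigma\le0$ on $X$, independent of $y$, such that
$$\omega_T=\omega_\sigma-\tau\Ric(\omega_\sigma)+\ddb\psi_\sigma,\qquad\int_X|\psi_\sigma|\,d\nu_{y;\sigma}\le N\tau.$$
\item[ii)] If $f\in W^{1,2}(X)$ satisfies (\ref{adm}), then $\int_\sigma^T\int_X|\nabla f|^2d\nu_{y;r}\,dr\le N\tau$.
\item[iii)] If $f\in\mathcal F$, then $\int_X|f-f(y)|\,d\nu_{y;\sigma}\le2N\sqrt\tau$, and $f$ is $8N$-Lipschitz on $(Y,d)$.
\end{itemize}
\end{lemma}

\begin{proof}
The functions $\psi_\sigma^t=\varphi_t-\varphi_\sigma-(t-\sigma)\dot\varphi_\sigma$ converge uniformly as $t\to T$. Let $\psi_\sigma$ be their limit minus $\frac12R_0\tau^2$. Then i) follows from Lemma \ref{trace}.

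If $\pi(x)=y$, then (\ref{adm}) and (\ref{e33}) give
$$\int_X|\nabla f|^2d\nu_{y;r}\le\lim_{t\to T}\int_X\tr_{\omega_r}\omega_t\,d\nu_{x,t;r}.$$
So ii) follows from (\ref{e22}) and Fatou's lemma.

By (\ref{e34}), $\pi_*\nu_{y;\sigma}\to\delta_y$ as $\sigma\to T$. Lemma \ref{sum} applied to $|f-f(y)|$ gives the inequality in iii). Now suppose that $\tau=d(y,y')^2\le T$. By Proposition \ref{heat} v) and Pinsker's inequality, the measure $\min(\nu_{y;\sigma},\nu_{y';\sigma})$ has mass at least $\frac12$. Integrating $|f(y)-f(y')|\le|f-f(y)|+|f-f(y')|$ against it gives $|f(y)-f(y')|\le8Nd(y,y')$. This suffices, since $d$ is a length metric.
\end{proof}

The next lemma produces the complex line. The use of heat solutions as splitting maps follows Bamler \cite{Ba2}. The construction of a conjugate function from $\langle J\nabla u,\nabla b\rangle$ is due to Hallgren and Jian \cite{HJ}. We prove the version that we need.

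\begin{lemma}\label{split}
Let $p\in Y$ and $f\in\mathcal F$, and let $\Box u=0$ and $|\nabla u|\le1$ on $X\times(s,T)$. Put $b=-\log K_p$, and let $\E$ denote integration against $\nu_{p;T-\tau}$. For any $\varepsilon>0$ there are a $\tau\in(0,\varepsilon)$ and a smooth function $v$ on $X$ such that, at the time $T-\tau$,
$$\tau\E|\nabla^2u|^2+\tau^2\E\Big|\Ric+\nabla^2b-\frac g{2\tau}\Big|^2+\E|\nabla v-J\nabla u|^2\le\varepsilon,\qquad\E|\nabla f|^2\le4N.$$
\end{lemma}

\begin{proof}
By (\ref{a2}) and Proposition \ref{heat} iv), $\E|\nabla u|^2$ has a limit $c$ as $\tau\to0$, and
$$q(\tau)=\E|\nabla^2u|^2+\tau\E\Big|\Ric+\nabla^2b-\frac g{2\tau}\Big|^2$$
is integrable near $\tau=0$. Since $\Box R=2|\Ric|^2$ and $-R_0\le\E R\le n/\tau$, we also have $\int_a^{2a}\E|\Ric|^2d\tau\le N/(2a)$. Hence there are $\tau_j\to0$ at which $\tau q(\tau)\to0$ and $\tau^2\E|\Ric|^2\le C$.

Rescale the flow parabolically so that $\tau_j$ becomes $1$, and divide $u$ and $f$ by $\sqrt{\tau_j}$. We omit the index $j$. Then $q(1)+\int_0^1q\,d\tau\to0$.

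We first work at $\tau=1$. There $\E|\nabla^2b|^2\le C$. Since
$$\E|\nabla b|^4=\E\dv(|\nabla b|^2\nabla b)\le C\,\E\big(|\nabla b|^2|\nabla^2b|\big),$$
also $\E|\nabla b|^4\le C$. The field $V=J\nabla u$ is divergence free, so $\xi:=-\dv_\nu V=\langle V,\nabla b\rangle$. By (\ref{a4}), $\E\xi^2\to c/2$.

Choose $\Lambda=\Lambda_j\to\infty$ with $\Lambda q(1)\le1$, and put
$$B=\frac{\nabla b}{\sqrt{1+|\nabla b|^2/\Lambda}},\qquad v_0=2\langle V,B\rangle.$$
Then $|B|^2\le\Lambda$ and $|\nabla B|\le|\nabla^2b|$. The bound on $\E|\nabla b|^4$ gives $\E|v_0-2\xi|^2\to0$. Therefore
$$\E|\nabla v_0|^2\le C,\qquad\E v_0^2\to2c,\qquad\E\langle\nabla v_0,V\rangle=\E(\xi v_0)\to c.$$

Let $v$ solve the heat equation with initial value $v_0$ at $\tau=1$. From $\Box v^2=-2|\nabla v|^2$ and (\ref{a2}),
$$\int_0^1\E|\nabla v|^2d\tau\le c+o(1),\qquad\int_0^1\E|\nabla^2v|^2d\tau\le C.$$
By (\ref{a3}) and $\int_0^1q\,d\tau\to0$, we get $\E\langle\nabla v,V\rangle\to c$ uniformly for $\tau\in(0,1]$. Thus
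$$\int_0^1\E|\nabla v-V|^2d\tau\le c-2c+c+o(1)=o(1).$$
By Lemma \ref{limit} ii), $\E|\nabla f|^2\le4N$ on a subset of $[\frac12,1]$ of measure at least $\frac14$. For large $j$, this subset contains a $\tau$ at which $q(\tau)+\E|\nabla v-V|^2\le\varepsilon$. The asserted inequalities are scale invariant, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stl}]
Suppose that $f(y')-f(y)>d(y,y')$. Let $\gamma$ be a unit speed minimal geodesic from $y$ to $y'$.

\vskip2mm
\noindent\emph{Step 1. Rescaling.}
Take $x\in\pi^{-1}(y)$, and let $u^s$ be as in (\ref{e36}). The functions $u^s_T$ are $1$-Lipschitz on $(Y,d)$, and they converge uniformly to $d(y,\cdot)$ as $s\to T$. Hence $(u_T^s\circ\gamma)'\to1$ in $L^1$. The function $f\circ\gamma$ is Lipschitz, and on a set of positive measure its derivative exceeds some constant greater than $1$. So there are $s_i\to T$ and interior parameters $a_i$ at which the following derivatives exist and satisfy
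$$(u_T^{s_i}\circ\gamma)'(a_i)\to1,\qquad(f\circ\gamma)'(a_i)\to L>1.$$

Apply Lemma \ref{split} to $p_i=\gamma(a_i)$ and $u^{s_i}$, with $\varepsilon=\varepsilon_i$, to get $\tau_i$ and $v_i$. We let $\varepsilon_i\to0$ so fast that for each $l\in\mathbb R$, the point $p_{i,l}=\gamma(a_i+l\sqrt{\tau_i})$ is defined for large $i$, and
$$\frac{u_T^{s_i}(p_{i,l})-u_T^{s_i}(p_i)}{\sqrt{\tau_i}}\to l,\qquad\frac{f(p_{i,l})-f(p_i)}{\sqrt{\tau_i}}\to Ll.$$

From now on we work at the single time $\sigma_i=T-\tau_i$, with the metric $g=\tau_i^{-1}g_{\sigma_i}$ and the form $\omega=\tau_i^{-1}\omega_{\sigma_i}$. We omit the index $i$, and all limits are taken as $i\to\infty$. Write $\nu^l=\nu_{p_{i,l};\sigma_i}$ and $\nu=\nu^0$, and denote the corresponding integrals by $\E^l$ and $\E$. Replace $f$ by $(f-f(p_i))/\sqrt{\tau_i}$, and put
$$u_1=\frac{u^{s_i}(\cdot,\sigma_i)-u_T^{s_i}(p_i)}{\sqrt{\tau_i}},\qquad u_2=\frac{v_i-\E v_i}{\sqrt{\tau_i}},\qquad\psi=\frac{\psi_{\sigma_i}}{\tau_i}.$$
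Let $V_1=\nabla u_1$ and $V_2=JV_1$. For $a=1,2$ we have $|V_a|\le1$, $\E u_a=0$, and
\begin{gather}
\E\Big(|\nabla V_a|^2+|\nabla u_a-V_a|^2+\big|\Ric+\nabla^2b-\tfrac g2\big|^2\Big)\to0,\label{e41}\\
\Q{f}\le\omega-\Ric(\omega)+\ddb\psi,\qquad\psi\le0,\label{e42}\\
\E^lu_1\to l,\qquad\E^l|\psi|\le N,\qquad\E^l|f-Ll|\le2N+o(1).\label{e43}
\end{gather}
Moreover $\E|\nabla b|^2\le N$ and $\E|\nabla f|^2\le4N$. By the Poincar\'e inequality, $\E f^2\le C$.

\vskip2mm
\noindent\emph{Step 2. Moving the base point.}
Let $Z_l=\E e^{lu_1/2}$. Proposition \ref{heat} vi) gives $Z_l\le e^{l^2/4}$, and part v) gives
$$0\le\Ent\big(\nu^l\,\big|\,Z_l^{-1}e^{lu_1/2}\nu\big)=\Ent(\nu^l|\nu)-\frac l2\E^lu_1+\log Z_l\le\log Z_l-\frac{l^2}4+o(1).$$
Thus $Z_l\to e^{l^2/4}$, and this relative entropy tends to zero. By Pinsker's inequality,
\begin{equation}\label{e44}
\big\|\nu^l-e^{lu_1/2-l^2/4}\,\nu\big\|\to0
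\end{equation}
in total variation. The convergence of $Z_l$ for all $l$ implies $\E u_1^2\to2$. Since $\E u_1^2\le2\E|V_1|^2$ and $|V_1|\le1$, we conclude that $|V_1|=|V_2|\to1$ in $L^2(\nu)$.

\vskip2mm
\noindent\emph{Step 3. Integration by parts along the complex line.}
By (\ref{a4}) and (\ref{e41}), $\E(\dv_\nu V_a)^2\to\frac12$. Also
$$\E(u_a\dv_\nu V_a)=-\E\langle\nabla u_a,V_a\rangle\to-1,\qquad\E u_a^2\le2\E|\nabla u_a|^2\to2.$$
Expanding the square, we get $\dv_\nu V_a+u_a/2\to0$ in $L^2(\nu)$. Furthermore $V_au_c\to\delta_{ac}$ in $L^2(\nu)$.

Let $G(z)$ be the probability density on $\mathbb R^2$ proportional to $e^{-|z|^2/4}$. For $\chi\in C_c^\infty(\mathbb R^2)$, define a function on $X$ by
$$\widehat\chi=(\chi/G)(u_1,u_2).$$
It is bounded in $L^\infty$ and in $W^{1,2}(\nu)$, uniformly in $i$. Since $\partial_a(\chi/G)=(\partial_a\chi+z_a\chi/2)/G$, the preceding limits give
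\begin{equation}\label{e45}
\dv_\nu(\widehat\chi\,V_a)-\widehat{\partial_a\chi}\to0\qquad\text{in }L^2(\nu).
\end{equation}
In particular $\E\widehat{\partial_a\chi}\to0$. The laws of $(u_1,u_2)$ are tight, and any limit $m$ of them therefore satisfies $\partial_a(m/G)=0$. So $m=G\,dz$, that is,
\begin{equation}\label{e46}
\E\widehat\chi\to\int_{\mathbb R^2}\chi\,dz.
\end{equation}

Next, let $W=\nabla_{V_1}V_1-(\Delta u_1)V_1$. Then $\E|W|^2\to0$, and
$$\Ric(V_1,V_1)=\dv W-|\nabla^2u_1|^2+(\Delta u_1)^2.$$
Since $\E(h\dv W)=\E\langle W,h\nabla b-\nabla h\rangle$, we obtain
\begin{equation}\label{e47}
\E\big(h\Ric(V_1,V_1)\big)\to0
\end{equation}
for any sequence $h$ which is bounded in $L^\infty$ and in $W^{1,2}(\nu)$.

Fix $M\ge1$, and put $k=e^{\psi/M}\in(0,1]$ and $H=M(k-1)$. Then $\psi\le H\le0$. The trace of (\ref{e42}) gives $\Delta\psi\ge-N$, and so $\Delta k\ge-N$. Testing this against $k\,d\nu$ gives $\E|\nabla k|^2\le N+\E(|\nabla k||\nabla b|)$. Hence $k$ and $H$ are bounded in $L^\infty$ and in $W^{1,2}(\nu)$.

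Since $\psi$ is continuous and quasi-psh, the chain rule gives $\ddb H\ge k\ddb\psi$ as currents. Multiply (\ref{e42}) by $2k$ and evaluate it on $(V_1,V_2)$. This gives the inequality of measures
$$k(V_1f)^2\le k|V_1|^2-2k\Ric(V_1,V_1)+\sum_{a=1}^2\nabla^2H(V_a,V_a).$$
Using (\ref{e41}), and (\ref{e45}) twice, we find
\begin{align*}
\E\big(\widehat\chi\,\nabla^2H(V_a,V_a)\big)&=-\E\big(V_aH\cdot\dv_\nu(\widehat\chi V_a)\big)-\E\big(\widehat\chi\,\langle\nabla_{V_a}V_a,\nabla H\rangle\big)\\
&=-\E\big(\widehat{\partial_a\chi}\,V_aH\big)+o(1)=\E\big(H\,\widehat{\partial_a^2\chi}\big)+o(1).
\end{align*}
Together with (\ref{e46}) and (\ref{e47}), this shows that for $\chi\ge0$,
\begin{equation}\label{e48}
\E\big(\widehat\chi\,k(V_1f)^2\big)\le\int_{\mathbb R^2}\chi\,dz+\E\big(H\,\widehat{\Delta\chi}\big)+o(1).
\end{equation}

\vskip2mm
\noindent\emph{Step 4. Averaging over large discs.}
Fix a smooth, compactly supported probability density $\eta$ on $\mathbb R^2$. For $A>1$, let $\Gamma_A$ be the probability density proportional to $\log^+(A/|z|)$. It satisfies $\Delta\Gamma_A\ge-4A^{-2}\delta_0$. Let $\eta_l$ and $\chi_l$ be the translates of $\eta$ and $\eta*\Gamma_A$ by $(l,0)$. Then $\Delta\chi_l\ge-4A^{-2}\eta_l$. Since $G(z-(l,0))/G(z)=e^{lz_1/2-l^2/4}$, we also have
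\begin{equation}\label{e49}
\widehat{\eta_l}\le C_0\,e^{lu_1/2-l^2/4},\qquad\widehat{\chi_l}\le C_A\,e^{lu_1/2-l^2/4}.
\end{equation}
Here $C_0$ depends only on $\eta$, and $C_A$ depends only on $\eta$ and $A$.

As $H$ is bounded and $\psi\le H\le0$, it follows from (\ref{e43}), (\ref{e44}) and (\ref{e49}) that
$$\E\big(H\,\widehat{\Delta\chi_l}\big)\le4A^{-2}\,\E\big(|H|\widehat{\eta_l}\big)\le4C_0NA^{-2}+o(1).$$
Put $L_A=(1+4C_0NA^{-2})^{1/2}$. By (\ref{e46}), (\ref{e48}) and the Cauchy-Schwarz inequality,
$$\limsup\E\big(\widehat{\chi_l}\,k\,V_1f\big)\le L_A.$$
We have $\E(1-k)^2\le\E|\psi|/M\le N/M$ and $\E|\nabla f|^2\le4N$. Letting $M\to\infty$ therefore removes the factor $k$.

Now set $F(l)=\E(\widehat{\chi_l}f)$. By (\ref{e45}),
$$F'(l)=-\E\big(f\,\widehat{\partial_1\chi_l}\big)=\E\big(\widehat{\chi_l}\,V_1f\big)+o(1).$$
These derivatives are bounded on compact intervals, uniformly in $i$. Fatou's lemma gives
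\begin{equation}\label{e410}
\limsup\big(F(l)-F(0)\big)\le L_A\,l,\qquad l>0.
\end{equation}

On the other hand, for any $M'>0$, (\ref{e43}), (\ref{e44}) and (\ref{e49}) give
$$\E\big(\widehat{\chi_l}\min(|f-Ll|,M')\big)\le2NC_A+o(1).$$
Since $\E f^2\le C$, we may let $M'\to\infty$. With (\ref{e46}), we obtain $\limsup|F(l)-Ll|\le2NC_A$ for every $l$. Comparing this with (\ref{e410}),
$$Ll\le L_A\,l+4NC_A\qquad\text{for all }l>0.$$
Let $l\to\infty$, and then $A\to\infty$. We get $L\le1$, which is a contradiction.
\end{proof}

\section{Proofs of Theorem \ref{t2} and Theorem \ref{t3}}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\pi(x)=y$. The functions $f_t=d_t(x,\cdot)$ converge uniformly to $d(y,\cdot)$, and they are bounded in $W^{1,2}(X)$ by (\ref{e24}). The inequality $\Q{f_t}\le\omega_t$ passes to the limit by weak lower semicontinuity. So $d(y,\cdot)\in\mathcal F$. Together with Theorem \ref{stl}, this proves the formula for $d$.

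Suppose that $\pi$ is biholomorphic over $U=Y\backslash S$, and identify $U$ with $\pi^{-1}(U)$. By (\ref{schwarz}) and $\omega_t^n\le C\Omega$, the metrics $g_t$ are uniformly equivalent on compact subsets of $U$. The interior estimates of \cite{ShW} then give smooth convergence to a K\"ahler metric $g_T$ on $U$. Its distance function $d_U$ satisfies $d\le d_U$.

For the opposite inequality, fix $y_0\in U$ and let $f=\min(d_U(y_0,\cdot),D+1)$. This function is bounded and locally Lipschitz on $U$, and $\Q{f}\le\omega_T$ there. Since $X\backslash U$ has real codimension at least two, $f$ lies in $W^{1,2}(X)$ and satisfies (\ref{adm}) on $X$.

By Lemmas \ref{limit} ii) and \ref{sum}, the continuous functions $y\mapsto\int f\,d\nu_{y;\sigma}$ converge uniformly on $Y$ as $\sigma\to T$. By (\ref{e34}), the limit equals $f$ on $U$. Thus $f$ extends to an element of $\mathcal F$, and Theorem \ref{stl} gives $f\le d(y_0,\cdot)\le D$. Hence $d_U=d$ on $U$. Finally, $U$ is dense in the compact space $(Y,d)$.
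\end{proof}

We turn to Theorem \ref{t3}. Let $U=Y\backslash S$ be a Zariski open set over which both $\pi$ and $\pi^+$ are biholomorphic, and regard it as a subset of $X$ and of $X^+$. Put $\theta=(\pi^+)^*\omega_Y$. Using local equations of $S$ and a partition of unity, choose a smooth function $\rho\le0$ on $U$ such that $\theta+\ddb\rho\ge0$ and $\rho\to-\infty$ along $S$.

As $K_{X^+}$ is relatively ample, there are a volume form $\Omega^+$ on $X^+$ and a $\delta>0$ such that $\beta=\theta+\delta\ddb\log\Omega^+$ is K\"ahler. We use the time variable $r=t-T$, and we put $\theta^+_r=(1-r/\delta)\theta+(r/\delta)\beta$. The continued flow of \cite{ST} is $\omega_r^+=\theta_r^++\ddb\varphi^+_r$, where
\begin{equation}\label{ma+}
\dot\varphi^+_r=\log\frac{(\theta_r^++\ddb\varphi^+_r)^n}{\Omega^+},\qquad\varphi^+_0=\varphi_T.
\end{equation}
The solution is smooth for $0<r\le\delta$ and continuous up to $r=0$.

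For completeness, we recall how it is obtained. Uniformly bounded smooth solutions of the equation in (\ref{ma+}) satisfy uniform $C^k$ estimates away from their initial time (\cite{ST,GZ}). By Richberg's theorem, there are smooth, strictly $\theta_\varepsilon^+$-psh functions which tend uniformly to $\varphi_T$ as $\varepsilon\to0$. Start the flow from them at $r=\varepsilon$. Up to an error that vanishes with $\varepsilon$, the solutions lie between the barriers
$$(1-r/\delta)\varphi_T+\int_0^r(n\log r'-C)\,dr'\qquad\text{and}\qquad h+C_hr,$$
where $h>\varphi_T$ is any smooth function. By the maximum principle they converge uniformly, and the limit is $\varphi^+$.

\begin{lemma}\label{vol}
There is a $p>1$ such that $(\omega_r^+)^n/\Omega^+$ is bounded in $L^p(\Omega^+)$ for $0<r\le\delta$.
\end{lemma}

\begin{proof}
Let $\lambda=\log(\Omega/\Omega^+)$ on $U$. Locally over $Y$, a multiple of $K_{X^+}$ is generated by holomorphic pluri-canonical forms, and these extend holomorphically to $X$. So $\lambda$ is bounded below. On a common resolution of $X$ and $X^+$, the forms $\Omega$ and $\Omega^+$ are smooth volume forms multiplied by the squared norms of holomorphic Jacobians. Hence $e^\lambda\in L^p(\Omega^+)$ for some $p>1$.

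Put $\Phi=(1+r/T)\varphi_T+r(\lambda+C_1)$. By the choice of $\Omega$,
$$\theta^+_r+\ddb\Phi=(1+r/T)\omega_T-(r/T)\omega_0\le(1+r/T)\omega_T\qquad\text{on }U.$$
Suppose that $\varphi^+-\Phi+\varepsilon\rho$ is positive somewhere on $U\times[0,\delta]$, where $0<\varepsilon<1$. It then attains its maximum at a point with $r>0$. There $\omega_r^+\le C\omega_T$ by (\ref{schwarz}). Since $\omega_T^n\le C\Omega$, we get $\dot\varphi^+\le\lambda+C$ at that point. This contradicts $\dot\varphi^+\ge\dot\Phi$ if $C_1$ is large. Therefore $\varphi^+_r-\varphi_T\le r(\lambda+C)$.

The identity (\ref{e23}) also holds when the fixed time $t$ precedes $\sigma$. The maximum principle then gives
$$(r-\varepsilon)\dot\varphi_r^+\le\varphi_r^+-\varphi^+_\varepsilon+n(r-\varepsilon),\qquad0<\varepsilon<r.$$
Letting $\varepsilon\to0$, we obtain $\dot\varphi_r^+\le\lambda+C$.
\end{proof}

Let $d_r^+$ be the distance function of the metric associated with $\omega_r^+$.

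\begin{lemma}\label{out}
As $r\to0$, $\omega_r^+\to\omega_T$ locally uniformly on $U$, and $d_r^+\to d$ locally uniformly on $U\times U$.
\end{lemma}

\begin{proof}
We approximate $\omega_T$ by smooth K\"ahler forms on $X^+$ for which a cut-off of a given distance function is almost $1$-Lipschitz.

Choose a smooth convex function $m$ with $m(z)=z$ for $z\ge-\frac12$, with $m$ constant for $z\le-3$, and with $m''>0$ on $[-2,-1]$. Choose a smooth $\zeta:\mathbb R\to[0,1]$ which vanishes for $z\le-2$ and equals $1$ for $z\ge-1$. Then $(\zeta')^2\le C_2m''$. Fix $B>1$. For large integers $j$, put $a=B/j$, $r_j=a\delta$, and
$$h_j=\widetilde{\max}\big((1-3a)\varphi_T+a\rho,\ -\sup|\varphi_T|-2B-2\big)+B\,m(\rho/j).$$
Here $\widetilde{\max}$ is a regularized maximum which agrees with the maximum when its arguments differ by at least $1$.

The functions $h_j$ are constant near $X^+\backslash U$, so they are smooth on $X^+$. They are uniformly bounded, and
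\begin{equation}\label{e51}
(1-3a)\varphi_T+2a\rho\le h_j\le\varphi_T+o(1).
\end{equation}
The first inequality is an equality on $\{\rho\ge-j/2\}$. The forms $\tilde\omega_j=\theta^+_{r_j}+\ddb h_j$ satisfy $\tilde\omega_j\ge a\beta$, and they converge smoothly to $\omega_T$ on compact subsets of $U$. On $\{\rho\ge-2j\}$,
\begin{equation}\label{e52}
\tilde\omega_j\ge(1-3a)\omega_T+Bj^{-2}m''(\rho/j)\,\Q{\rho}.
\end{equation}

Let $h_j(r)$, $r\in[r_j,\delta/2]$, solve the equation in (\ref{ma+}) with $h_j(r_j)=h_j$, and let $\tilde\omega_j(r)$ be the corresponding flows. These solutions are uniformly bounded, and $h_j(r)\le\varphi_r^++o(1)$ by (\ref{e51}). For $r\le\delta/2$ we have $\theta_r^++\ddb\rho/2\ge(r/\delta)\beta$. By the concavity of $\log\det$, for each $\kappa\in(0,1)$ the function
$$(1-\kappa)\varphi_r^++\kappa\Big(\frac\rho2-C+\int_0^r(n\log r'-C)\,dr'\Big)$$
is a subsolution on $U$. For large $j$ it lies below $h_j$ at $r=r_j$, again by (\ref{e51}). Letting $j\to\infty$ and then $\kappa\to0$ shows that $h_j(r)\to\varphi_r^+$ on $U$. By the interior estimates, $\tilde\omega_j(r)\to\omega_r^+$ smoothly on $X^+$ for each $r\in(0,\delta/2]$.

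We now use pseudolocality (\cite[Theorem 10.3]{Pe}, \cite{Lu}). It says that on a ball where the initial metric has bounded curvature and a lower volume bound, the curvature of a compact Ricci flow stays bounded on a smaller ball for a definite time. So for each compact $Z\subset U$ and all large $j$, the curvature of $\tilde\omega_j(r)$ is at most $C_Z$ on $Z\times[r_j,\delta_Z]$. On that set,
\begin{equation}\label{e53}
e^{-C_Zr}\tilde\omega_j\le\tilde\omega_j(r)\le e^{C_Zr}\tilde\omega_j,
\end{equation}
after enlarging $C_Z$. This proves the first assertion. With Theorem \ref{t2}, it gives $\limsup_{r\to0}d_r^+\le d$ on $U\times U$.

Fix $y,y'\in U$, and let $f=d(y,\cdot)$ and $f_j=\zeta(\rho/j)f$. By (\ref{e52}),
$$|\nabla f_j|_{\tilde\omega_j}\le(1-3a)^{-1/2}+D\sqrt{C_2/B}.$$
Let $u_j$ solve the heat equation along $\tilde\omega_j(r)$ with initial value $f_j$. It satisfies the same gradient bound at all later times.

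By (\ref{e53}) and (\ref{a1}), for $\chi\in C_c^\infty(U)$ the heat solution with initial value $\chi$ differs from $\chi$ by at most $C_\chi r$, for small $r$ and large $j$. So the heat kernel measures based at $(y,r)$ and $(y',r)$ concentrate at $y$ and $y'$ as $r\to0$, uniformly for large $j$. Since $0\le f_j\le D$, and $f_j=f$ near these two points, it follows that
$$\lim_{r\to0}\limsup_{j\to\infty}\big|u_j(y',r)-u_j(y,r)-d(y,y')\big|=0.$$
Consequently $d(y,y')\le(1+D\sqrt{C_2/B})\liminf_{r\to0}d_r^+(y,y')$. Letting $B\to\infty$, we get $d_r^+\to d$ pointwise. The convergence is locally uniform by the first assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
We finish with a volume argument, as in \cite[Section 5]{RZ}. By \cite{GPSS1,GPSS2}, the following holds on a compact K\"ahler manifold. Suppose that a family of K\"ahler metrics has bounded classes, total volume bounded below, and volume densities bounded in $L^p$ for some $p>1$. Then there are $c,q>0$ such that every ball of radius $\varepsilon\le1$ has volume at least $c\varepsilon^q$. By Lemma \ref{vol}, this applies to $\omega_r^+$.

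Given $\varepsilon$, Lemma \ref{vol} and H\"older's inequality provide a compact set $Z\subset U$ with $\Vol_{\omega_r^+}(X^+\backslash Z)<c\varepsilon^q$ for all $r$. Thus $Z$ is $\varepsilon$-dense in $(X^+,d_r^+)$. After enlarging $Z$, it is also $\varepsilon$-dense in $(Y,d)$. By Lemma \ref{out}, $d_r^+\to d$ uniformly on $Z\times Z$. Hence $(X^+,d_r^+)$ converges to $(Y,d)$ as $r\to0$. The convergence for $t\uparrow T$ is Theorem \ref{t1}.
\end{proof}

\appendix
\section{Heat Kernels along the Ricci Flow}

The facts in this appendix are known. We state them for the flow $g_t$, whose real dimension is $2n$.

If $d\nu_\sigma=K\,dv_{g_\sigma}$ and $K$ solves the conjugate heat equation $-\partial_\sigma K=\Delta K-RK$, then
\begin{equation}\label{a1}
\frac d{d\sigma}\int_Xh\,d\nu_\sigma=\int_X\Box h\,d\nu_\sigma.
\end{equation}
For solutions $u$ and $v$ of the heat equation, Bochner's formula and its Hermitian polarization give
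\begin{gather}
\Box|\nabla u|^2=-2|\nabla^2u|^2=-|u_{jk}|^2-|u_{j\bar k}|^2,\label{a2}\\
\big|\Box\langle\nabla v,J\nabla u\rangle\big|\le2|\nabla^2v||\nabla^2u|.\label{a3}
\end{gather}
In particular, the heat flow does not increase Lipschitz constants.

At a fixed time, write $d\nu=e^{-b}dv_g$ and $\dv_\nu V=\dv V-\langle V,\nabla b\rangle$. Then for any vector field $V$,
\begin{equation}\label{a4}
\int_X(\dv_\nu V)^2d\nu=\int_X\big(\nabla_jV^k\nabla_kV^j+(\Ric+\nabla^2b)(V,V)\big)d\nu.
\end{equation}

The relative entropy of two probability measures is $\Ent(\nu'|\nu)=\int\log(d\nu'/d\nu)\,d\nu'$. Pinsker's inequality states that $\|\nu'-\nu\|^2\le2\Ent(\nu'|\nu)$.

\begin{proposition}\label{heat}
Let $0\le\sigma<t<T$ and $\tau=t-\sigma$. Write $\nu=\nu_{x,t;\sigma}$ and $b=-\log K(x,t;\cdot,\sigma)$.
\begin{itemize}
\item[i)] For $s<s'<T$, the functions $K(x,t;\cdot,\cdot)$ with $x\in X$ and $t\ge s'$ are bounded in every $C^k(X\times[0,s])$, and they have a common positive lower bound there.
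\item[ii)] $\int(|\nabla b|^2+R)\,d\nu\le n/\tau$. In particular, $\int|\nabla b|^2d\nu\le N/\tau$.
\item[iii)] If $\int h\,d\nu=0$, then $\int h^2d\nu\le2\tau\int|\nabla h|^2d\nu$.
\item[iv)] For $t\ge T/2$, we have $\int_0^t\tau\int|\Ric+\nabla^2b-g/(2\tau)|^2d\nu\,d\sigma\le C$, with $C$ independent of $x$ and $t$.
\item[v)] $\Ent(\nu_{x',t;\sigma}|\nu_{x,t;\sigma})\le d_t(x,x')^2/(4\tau)$.
\item[vi)] If $\Box u=0$ and $|\nabla u|\le1$ on $X\times[\sigma,t]$, then $\int e^{\lambda(u-u(x,t))}d\nu\le e^{\lambda^2\tau}$ for all $\lambda\in\mathbb R$.
\end{itemize}
\end{proposition}

\begin{proof}
By the reproduction formula, $K(x,t;\cdot,\cdot)$ is an average of the kernels $K(z,s';\cdot,\cdot)$, $z\in X$. This gives i). Part ii) is \cite[Proposition 5.13]{Ba1}, and iii) is the Poincar\'e inequality of Hein and Naber \cite{HN}.

For iv), Perelman's $\mathcal W$-entropy of $\nu_{x,t;\sigma}$ is non-positive, and its derivative in $\sigma$ is twice the integrand \cite{Pe}. At $\sigma=0$ it is bounded below, by i). Part vi) follows from (\ref{a1}) and $\Box e^{\lambda u}\ge-\lambda^2e^{\lambda u}$.

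Part v) is a logarithmic Harnack inequality in the sense of F.-Y. Wang \cite{Wa}, and we recall its proof. Let $P_{r,t}$ be the heat operator from the time $r$ to the time $t$. Put $h=d\nu_{x',t;\sigma}/d\nu_{x,t;\sigma}$ and $w_r=\log P_{\sigma,r}h$, so that $\Box w=|\nabla w|^2$. Let $c:[\sigma,t]\to X$ be a minimal $g_t$-geodesic from $x'$ to $x$. By (\ref{a2}), $|\nabla P_{r,t}w_r|^2\le P_{r,t}|\nabla w_r|^2$. Hence
$$\frac d{dr}(P_{r,t}w_r)(c(r))\ge P_{r,t}|\nabla w_r|^2-|\dot c|\big(P_{r,t}|\nabla w_r|^2\big)^{1/2}\ge-\frac{d_t(x,x')^2}{4\tau^2}.$$
The differentiated quantity equals the relative entropy at $r=\sigma$, and it vanishes at $r=t$. Integration proves v).
\end{proof}

\end{document}
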